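\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dv}{div}

\title{\Large\sc the minkowski inequality in hyperbolic space\\ via minimal hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip 8pt
\parindent 0pt
\maketitle

\begin{abstract}
We prove that the Minkowski inequality of Brendle, Hung and Wang holds for every closed mean-convex surface embedded in hyperbolic $3$-space, and for every closed embedded surface once $H$ is replaced by $|H|$. We also obtain it for hypersurfaces of dimension $3\le n\le 6$ whose area is at least that of the Euclidean unit $n$-sphere.
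\end{abstract}

\section{Introduction}

\subsection{Background}

The classical inequality of Minkowski says that a closed convex hypersurface $\Si$ in $\R^{n+1}$, $n\geq 2$, satisfies
\begin{equation}\label{mink}
\int_\Si H\geq \Phi(|\Si|),\qquad\text{where}\quad \Phi(x):=n\,|S^n|^{\frac1n}x^{\frac{n-1}{n}}.
\end{equation}
Here $|\Si|$ is the area, $|S^n|$ is the area of the Euclidean unit sphere, and $H$ is the \emph{sum} of the principal curvatures, positive on spheres. For $n=2$ we have $\Phi(x)=\sqrt{16\pi x}$. Guan and Li \cite{GL} extended \eqref{mink} to star-shaped hypersurfaces that are mean-convex, meaning $H\geq0$. Huisken extended it to boundaries of \emph{outward minimising} sets, that is, sets whose perimeter cannot be lowered by enlarging them; see \cite{AFM}.

Brendle, Hung and Wang found a counterpart in hyperbolic space $\Hy^{n+1}$. Fix a point $o\in\Hy^{n+1}$ and write
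$$f:=\cosh d(o,\cdot).$$
A \emph{domain} will always be a non-empty bounded connected open set, and its boundary need not be connected. They proved in \cite{BHW} that if a smooth domain $\Om$ is star-shaped about $o$, with mean-convex boundary $\Si$, then
\begin{equation}\label{bhw}
\int_\Si fH-n(n+1)\int_\Om f\geq \Phi(|\Si|).
\end{equation}
This is an instance of the inequality conjectured by Penrose and Gibbons for collapsing null shells \cite{penrose,gibbons,BW}.

The statement of \eqref{bhw} makes no reference to star-shapedness, which enters the proof in order to keep inverse mean curvature flow smooth. One is led to ask whether mean-convexity alone is enough. The furthest progress that we know of is due to Harvie, who used the weak flow of Huisken and Ilmanen \cite{HI}.

\begin{thm}[Harvie \cite{harvie}]\label{harvie_thm}
For $2\le n\le 6$, inequality \eqref{bhw} holds for every smooth outward minimising domain $\Om\subset\Hy^{n+1}$.
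\end{thm}

The weak flow cannot by itself go further. It begins by jumping to a least-area enclosure of $\Om$, so it never sees the area hidden inside that enclosure. A mean-convex surface can hide a lot: consider a ball sliced into many slabs, joined by thin necks.

A recent idea of Topping has changed the situation in $\R^3$. He replaces a region by a hull, due to Spadaro \cite{spadaro}, whose new boundary is minimal, so that the mean curvature of the hull is part of the mean curvature of the original surface. Planar slices of this hull have no holes, and a Crofton formula then gives the following, which we state in our normalisation of $H$.

\begin{thm}[Topping {\cite[Theorem 1.4 and Remark 1.5]{topping}}]\label{topping_thm}
A closed connected $C^{1,1}$ surface $M$ embedded in $\R^3$ satisfies
$$\int_M H_+\geq\int_{S^2}\Big(\max_{x\in M}\langle x,e\rangle-\min_{x\in M}\langle x,e\rangle\Big)\,d\sigma(e).$$
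\end{thm}

Miura \cite{miura} has treated the immersed case. Since then, three preprints \cite{LL,sharp,width} have proved that $\int|H|\geq\sqrt{16\pi|\Si|}$ for all closed surfaces embedded in $\R^3$. This answers a question from \cite{DHMT} and gives \eqref{mink} for all mean-convex surfaces in $\R^3$. For $n\geq3$ the Euclidean problem remains open, as far as we know.

\subsection{New results}

Our aim is to settle the problem in $\Hy^3$. In fact no sign condition is needed if we take the absolute value of the mean curvature.

\begin{thm}[Main theorem]\label{main_thm}
Suppose that $\Om\subset\Hy^3$ is a domain with smooth boundary $\Si$. Then for every $o\in\Hy^3$,
\begin{equation}\label{main_est}
\int_\Si f|H|-6\int_\Om f\geq\sqrt{16\pi|\Si|},
\end{equation}
with equality precisely when $\Om$ is a geodesic ball centred at $o$. In particular, \eqref{bhw} holds for every closed mean-convex surface embedded in $\Hy^3$.
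\end{thm}

\begin{rmk}
Summing over components extends \eqref{main_est} to disconnected $\Om$. Applying it to domains that shrink to $o$ recovers the Euclidean theorem of \cite{LL,sharp,width}.
\end{rmk}

\begin{rmk}
One cannot replace $|H|$ by $H$, or even by $H_+$. Indeed, remove $k$ disjoint balls of radius $\varepsilon$ from a fixed ball, with $k\varepsilon^2\to\infty$ and $k\varepsilon^3\to0$. The area diverges, while $\int fH_+$ is unchanged.
\end{rmk}

The method also gives a result in higher dimensions, where the corresponding Euclidean inequality is unknown.

\begin{thm}[Higher dimensions]\label{high_thm}
Suppose that $3\le n\le 6$, and that $\Om\subset\Hy^{n+1}$ is a domain with smooth boundary $\Si$ of area $|\Si|\geq|S^n|$. Then for every $o\in\Hy^{n+1}$,
\begin{equation}\label{high_est}
\int_\Si f|H|-n(n+1)\int_\Om f\geq\Phi(|\Si|),
\end{equation}
with equality precisely when $\Om$ is a geodesic ball centred at $o$.
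\end{thm}

We have not been able to remove the area restriction. Doing so would prove the Euclidean conjecture in the same dimension, again by shrinking. The restriction $n\le6$ comes only from Theorem \ref{harvie_thm} and the regularity of the hull. We do not treat the positive-mass versions of \eqref{bhw} that also appear in \cite{BHW}.

The outline of our proof is that of the Euclidean argument in \cite{width}; see also \cite{sharp}. One applies the known inequality to a hull with minimal free boundary, pays for the hidden area using the mean curvature that the hull does not touch, and uses Theorem \ref{topping_thm} to check that the payment is sufficient. In $\R^3$ the second step rests on the position vector field, which has the same divergence along every tangent plane at every point. Hyperbolic space has no field of this kind with non-zero divergence. Its conformal fields measure a \emph{weighted} area, which the hull does not minimise. Our main observation is that the resulting error is controlled by the volume between $\Om$ and its hull, and that the volume term in \eqref{bhw} absorbs it.

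This is more than a convenience of the proof, as the next remark shows.

\begin{rmk}\label{dLG_rmk}
De Lima and Gir\~ao \cite{dLG} proved a companion to \eqref{bhw} without a volume term. For star-shaped mean-convex surfaces in $\Hy^3$ it reads
$$\int_\Si fH\geq 8\pi\big(x^{1/2}+x^{3/2}\big),\qquad x:=\frac{|\Si|}{4\pi}.$$
Unlike \eqref{main_est}, this fails for a pair of disjoint convex bodies. Cut the ball of radius $\rho$ about $o$ along a plane through $o$, and approximate each half from inside by smooth convex bodies. Write $s=\sinh\rho$ and $c=\cosh\rho$. Each half has a right-angled edge of length $2\pi s$, so in the limit
$$\int_\Si fH=8\pi sc^2+2\pi^2sc=8\pi s^3+2\pi^2s^2+O(s),\qquad x=s^2+c-1.$$
The right-hand side is $8\pi s^3+12\pi s^2+O(s)$, which is larger when $\rho$ is large.
\end{rmk}

Finally, view $\Hy^3$ as the unit hyperboloid in Minkowski space $\R^{3,1}$. A surface in $\Hy^3$ with position vector $x$ and outward unit normal $\nu$ has future null normals $L=x+\nu$ and $\underline L=x-\nu$. We obtain the Gibbons--Penrose inequality for all mean-convex surfaces in the hyperboloid.

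\begin{cor}\label{GP_cor}
If $\Si$ is a closed mean-convex surface embedded in $\Hy^3\subset\R^{3,1}$, then every future unit timelike vector $T$ satisfies
$$-\int_\Si(\dv_\Si L)\,\langle\underline L,T\rangle\geq\sqrt{16\pi|\Si|}.$$
\end{cor}

\section{Proofs}

Throughout, $2\le n\le 6$. For a domain $E\subset\Hy^{n+1}$ with $C^{1,1}$ boundary and outward unit normal $\nu$, we abbreviate
$$Q(E):=\int_{\pa E}f|H|-n(n+1)\int_Ef.$$
Every smooth vector field $W$ satisfies the first variation formula
\begin{equation}\label{first_var}
\int_{\pa E}\dv_{\pa E}W=\int_{\pa E}H\langle W,\nu\rangle.
\end{equation}
If $g$ is a linear combination of functions $\cosh d(p,\cdot)$, then $\nabla^2g=g\,\langle\cdot,\cdot\rangle$. Applying \eqref{first_var} and the divergence theorem to $\nabla g$ gives
\begin{equation}\label{mink_form}
\int_{\pa E}H\,\pa_\nu g=n\int_{\pa E}g,\qquad \int_{\pa E}\pa_\nu g=(n+1)\int_Eg.
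\end{equation}

We begin with the hull. Given a smooth domain $\Om$, minimise perimeter among bounded sets containing $\Om$, and let $K$ be a minimiser of greatest volume. This is the strictly minimising hull of \cite{HI}.

\begin{lem}[The hull]\label{hull_lem}
The set $K$ can be taken to be a domain with connected $C^{1,1}$ boundary, with the following properties.
\begin{enumerate}
\item Every closed geodesic ball containing $\Om$ also contains $K$.
\item We have $H_{\pa K}=0$ on $\pa K\setminus\pa\Om$. On $\pa K\cap\pa\Om$ the outward normals agree, and $H_{\pa K}=H_{\pa\Om}\geq0$ almost everywhere.
\item $Q(K)\geq\Phi(|\pa K|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Intersecting a set with a geodesic ball strictly lowers its perimeter, unless the set already lies in the ball up to a null set. This gives existence and the first property. The $C^{1,1}$ regularity and the second property are \cite[Theorem 1.3 and (1.15)]{HI}.

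We could lower the perimeter by deleting a component of $K$ disjoint from $\Om$, or by filling a bounded component of its complement. Hence $K$ and its complement are connected, and so is $\pa K$ by the Jordan--Brouwer theorem.

By \cite[Lemma 5.6]{HI}, $K$ is a $C^1$ limit of smooth outward minimising domains $K_j$ with $H>0$ and uniformly bounded second fundamental form. (These come from running mean curvature flow from $\pa K$ for a short time, and the argument is the same in each of our dimensions; cf.\ \cite[\S1]{AFM}.) As local graphs, the boundaries converge in $C^1$ and weakly-$*$ in $W^{2,\infty}$. Because $H$ is linear in the second derivatives, we have $\int_{\pa K_j}fH\to\int_{\pa K}fH$. The third property follows on applying Theorem \ref{harvie_thm} to $K_j$.
\end{proof}

From now on we write
$$U:=\overline K\setminus\Om,\qquad D:=|\pa\Om|-|\pa K|\geq0,$$
so $D$ is the hidden area that we have to recover. Although $K$ need not minimise a weighted area, a cut-and-paste argument shows that it does so up to a volume term.

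\begin{lem}\label{weight_lem}
If $g\geq1$ is a smooth function on $\Hy^{n+1}$, then
$$D\le\int_{\pa\Om}g-\int_{\pa K}g+\int_U|\nabla g|.$$
\end{lem}

\begin{proof}
For $s>1$, the set $E_s:=\Om\cup(K\cap\{g<s\})$ contains $\Om$, so its perimeter is at least $|\pa K|$. It agrees with $\Om$ on $\{g>s\}$ and with $K$ on $\{g<s\}$, and the rest of its boundary lies in $U\cap\{g=s\}$. Therefore
$$|\pa K|\le|\pa\Om\cap\{g>s\}|+|\pa K\cap\{g<s\}|+|U\cap\{g=s\}|,$$
and in particular
$$|\pa K\cap\{g>s\}|\le|\pa\Om\cap\{g>s\}|+|U\cap\{g=s\}|.$$
Integrating over $s\in(1,\infty)$ and using the coarea formula gives
$$\int_{\pa K}(g-1)\le\int_{\pa\Om}(g-1)+\int_U|\nabla g|,$$
which is the claim.
\end{proof}

We would like to use a weight $g$ for which \eqref{mink_form} holds and $|\nabla g|$ is small compared with $f$. The choice $g=f$ would be enough for the inequality in Theorem \ref{high_thm}. For small surfaces we need a weight that is adapted both to $\Om$ and to $o$.

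\begin{lem}[Recovering the hidden area]\label{comp_lem}
If $\Om$ lies in a closed geodesic ball of radius $R$, and $t:=\tanh R$, then
\begin{equation}\label{comp_est}
Q(\Om)\geq Q(K)+\frac nt\,D+n^2\int_Uf.
\end{equation}
\end{lem}

\begin{proof}
Let $p$ be the centre of the ball, and define
$$u:=\cosh d(p,\cdot),\qquad g:=(1-t^2)u+t^2f\geq1.$$
Within the ball we have $|\nabla u|^2\le\sinh^2R=t^2/(1-t^2)$, while $|\nabla f|^2=f^2-1$ everywhere. By convexity of the squared norm,
\begin{equation}\label{grad_g}
|\nabla g|^2\le(1-t^2)|\nabla u|^2+t^2|\nabla f|^2\le t^2f^2
\end{equation}
within the ball, and hence on $\overline K$.

Write $S:=\pa\Om\setminus\pa K$, and subtract the first identity of \eqref{mink_form} for $K$ from the same identity for $\Om$. By Lemma \ref{hull_lem}, the contact set cancels and the rest of $\pa K$ contributes nothing to the mean curvature integral, so
$$n\int_{\pa\Om}g-n\int_{\pa K}g=\int_SH\,\pa_\nu g.$$
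Combining this with Lemma \ref{weight_lem} and \eqref{grad_g} yields
\begin{equation}\label{D_est}
\frac nt\,D\le\int_Sf|H|+n\int_Uf.
\end{equation}
On the other hand, Lemma \ref{hull_lem} also gives
$$Q(\Om)-Q(K)=\int_Sf|H|+n(n+1)\int_Uf,$$
and \eqref{comp_est} follows.
\end{proof}

To see what remains to be done for $n=2$, note that squaring \eqref{comp_est} gives
$$Q(\Om)^2\geq16\pi|\pa K|+\frac{4Q(K)}{t}\,D.$$
We therefore want $Q(K)\geq4\pi t$. Lemma \ref{hull_lem} does not provide this when the hull is long and thin, and it is here that Topping's theorem is needed. We transfer it to $\Hy^3$ through the Poincar\'e model.

\begin{lem}\label{width_lem}
Suppose that $K\subset\Hy^3$ is a domain with connected $C^{1,1}$ boundary and $H\geq0$. Let $R$ be the radius of the smallest closed geodesic ball containing $K$, and let $\tau:=\tanh(R/2)$. Then
$$\int_{\pa K}H\geq\frac{32\pi\tau}{4+\tau^2}.$$
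\end{lem}

\begin{proof}
We work in the Poincar\'e model with the centre $p$ of this ball at the origin. The metric is $\lambda^2|dx|^2$ with $\lambda=2/(1-|x|^2)$, and the ball is $\{|x|\le\tau\}$. Bars denote Euclidean quantities.

First we bound the Euclidean mean width from below. This step is Linhart's inequality \cite{linhart}, and we include the short argument. The origin lies in the Euclidean convex hull of $\pa K\cap\{|x|=\tau\}$, since otherwise we could move $p$ and reduce $R$. Thus there are finitely many distinct unit vectors $v_i$, with $\tau v_i\in\pa K$, such that
$$m(e):=\max_i\langle e,v_i\rangle\geq0\qquad\text{for all }e\in S^2.$$
The part of $S^2$ on which the maximum is attained by a given $v_i$ is a union of great circle arcs from $v_i$, each of length $\phi_0\le\pi/2$. Along each arc,
$$\int_0^{\phi_0}\big(\cos\phi-\tfrac12\big)\sin\phi\,d\phi=\tfrac12\cos\phi_0\,(1-\cos\phi_0)\geq0.$$
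Hence $\int_{S^2}m\,d\sigma\geq2\pi$. The width of $\pa K$ in the direction $e$ is at least $\tau(m(e)+m(-e))$, so Theorem \ref{topping_thm} gives
\begin{equation}\label{euc_est}
\int_{\pa K}\bar H_+\,d\bar A\geq4\pi\tau.
\end{equation}

Next we return to hyperbolic quantities. With $y:=\langle x,\bar\nu\rangle$ denoting the Euclidean support function, we have
$$\bar H=\lambda(H-2y),\qquad d\bar A=\lambda^{-2}dA.$$
As $H\geq0$, we have $(H-2y)_+\le H+|y|-y$, and \eqref{euc_est} implies
$$\int_{\pa K}(1-|x|^2)\,(H+|y|-y)\,dA\geq8\pi\tau.$$
The Euclidean divergence theorem shows that
$$\int_{\pa K}(1-|x|^2)\,y\,dA=2\int_{\pa K}\langle\lambda x,\bar\nu\rangle\,d\bar A=2\int_K\overline{\dv}(\lambda x)\,dx\geq0.$$
Since $|y|\le\tau$, we deduce that
\begin{equation}\label{hyp_est}
\int_{\pa K}(1-|x|^2)H\,dA+\tau|\pa K|\geq8\pi\tau.
\end{equation}

To remove the area term, let $r:=d(p,\cdot)$ and consider the smooth field $W:=\tanh(r/2)\,\pa_r$, whose hyperbolic length is $|x|$. Its covariant derivative is symmetric, with eigenvalue $\frac12(1-|x|^2)$ in the radial direction and $\frac12(1+|x|^2)$ in the other two. Its trace over any plane is thus at least $1$, and \eqref{first_var} gives
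$$|\pa K|\le\int_{\pa K}|x|\,H\,dA.$$
Insert this into \eqref{hyp_est} and use $1-|x|^2+\tau|x|\le1+\tau^2/4$ to conclude.
\end{proof}

Lemma \ref{width_lem} says nothing about the negative volume term in $Q(K)$. However, we only need it when $\pa K$ has small area, and then the isoperimetric inequality keeps that term under control.

\begin{lem}\label{lower_lem}
Suppose that $n=2$ and $K$ is the hull of $\Om$. Let $R$ be the radius of the smallest closed geodesic ball containing $\Om$, and let $t:=\tanh R$. Then $Q(K)\geq4\pi t$.
\end{lem}

\begin{proof}
If $|\pa K|\geq\pi t^2$, this follows from the third property in Lemma \ref{hull_lem}. We may therefore assume that $|\pa K|<\pi t^2$.

The Euclidean isoperimetric inequality $\operatorname{Per}(E)^3\geq36\pi\operatorname{Vol}(E)^2$ is valid in $\Hy^3$, because geodesic balls are isoperimetric there and satisfy it \cite[\S10]{BZ}. It gives first that $\operatorname{Vol}(K)\le\pi t^3/6$, and then that
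$$\operatorname{Per}(E)\geq\frac6t\operatorname{Vol}(E)\qquad\text{for all }E\subset K.$$
Taking $E=K\cap\{f>s\}$ and integrating over $s>0$, we obtain
$$\frac6t\int_Kf\le\int_{\pa K}f+\int_K|\nabla f|\le\int_{\pa K}f+\int_Kf.$$
Set $\theta:=3t/(6-t)<1$. By \eqref{mink_form} and the fact that $H\geq0$ on $\pa K$,
$$6\int_Kf\le2\theta\int_{\pa K}f\le\theta\int_{\pa K}H|\nabla f|.$$
Because $\cosh r-\theta\sinh r\geq\sqrt{1-\theta^2}$ for all $r$, it follows that
\begin{equation}\label{Q_H}
Q(K)\geq\int_{\pa K}H\big(f-\theta|\nabla f|\big)\geq\sqrt{1-\theta^2}\int_{\pa K}H.
\end{equation}

By Lemma \ref{hull_lem}, $K$ and $\Om$ have the same smallest enclosing ball, and Lemma \ref{width_lem} applies to $K$. As $t=2\tau/(1+\tau^2)$ and $0<\tau<1$, it gives
\begin{equation}\label{gain}
\Big(\frac1{4\pi t}\int_{\pa K}H\Big)^2\geq\Big(1+\frac{3\tau^2}{4+\tau^2}\Big)^2\geq1+\frac65\tau^2.
\end{equation}
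Meanwhile $\theta=3\tau/(3-\tau+3\tau^2)$, and
$$(3-\tau+3\tau^2)^2-9\tau^2=8+(1+\tau^2)(1-3\tau)^2\geq8,$$
so that
\begin{equation}\label{loss}
\frac1{1-\theta^2}\le1+\frac98\tau^2.
\end{equation}
Since $\frac65>\frac98$, the lemma follows from \eqref{Q_H}, \eqref{gain} and \eqref{loss}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main_thm} and \ref{high_thm}]
In both cases we prove the stronger estimate
\begin{equation}\label{strong}
Q(\Om)\geq\Phi(|\Si|)+n^2\int_Uf.
\end{equation}
For $n=2$, take $R$ and $t$ as in Lemma \ref{lower_lem}. That lemma and Lemma \ref{hull_lem} give
$$\Big(Q(K)+\frac2tD\Big)^2\geq Q(K)^2+\frac{4Q(K)}tD\geq16\pi|\pa K|+16\pi D=16\pi|\Si|,$$
and \eqref{strong} follows from Lemma \ref{comp_lem}.

For $3\le n\le6$, choose any closed ball containing $\Om$, of radius $R$, and let $t=\tanh R<1$. We only use that
\begin{equation}\label{area_cond}
|\Si|>|S^n|\,t^n.
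\end{equation}
The function $\Psi(x):=\Phi(x)-nx/t$ is concave, with $\Psi(0)=0$, and $\Psi(|\Si|)<0$ by \eqref{area_cond}. Since $0<|\pa K|\le|\Si|$, we have $\Psi(|\pa K|)\geq\Psi(|\Si|)$. In other words,
$$\Phi(|\pa K|)+\frac ntD\geq\Phi(|\Si|),$$
and \eqref{strong} follows from Lemmas \ref{hull_lem} and \ref{comp_lem}.

It remains to discuss equality. The average of $f$ over the sphere of radius $r$ about a point $z$ is $\cosh d(o,z)\cosh r$. A ball $B$ centred at $z$ consequently has
$$Q(B)=\cosh d(o,z)\,\Phi(|\pa B|),$$
so it gives equality exactly when $z=o$.

Conversely, suppose that $Q(\Om)=\Phi(|\Si|)$. By \eqref{strong}, $U$ has measure zero, so $\Om=K$. In particular $\Si$ is connected and $H\geq0$. Our inequality holds for all small smooth perturbations of $\Om$; for $n\geq3$ this is because \eqref{area_cond} is an open condition. Hence $Q(\Om)-\Phi(|\Si|)$ is stationary under normal variations supported in $\{H>0\}$.

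Write $A$ for the second fundamental form and $h:=\pa_\nu f$. A normal speed $v$ changes $H$ at the rate $-\Delta_\Si v-(|A|^2-n)v$, and $\Delta_\Si f=nf-Hh$. Stationarity therefore means that
\begin{equation}\label{EL}
f(H^2-|A|^2)+2Hh-n(n+1)f=\Phi'(|\Si|)\,H\qquad\text{on }\{H>0\}.
\end{equation}
As $|h|\le f$ and $\Phi'>0$, this forces $H^2+2H\geq n(n+1)$ on $\{H>0\}$. That set is thus closed as well as open. It contains the point of $\Si$ furthest from $o$, so it is all of $\Si$.

We finish with the computation behind the monotonicity formula of \cite{BHW}. Divide \eqref{EL} by $H$ and integrate. Using $|\Si|\,\Phi'(|\Si|)=\frac{n-1}nQ(\Om)$ and the second identity of \eqref{mink_form}, we find that
$$\int_\Si\frac fH\Big(|A|^2-\frac{H^2}n\Big)+(n+1)\Big(n\int_\Si\frac fH-(n+1)\int_\Om f\Big)=0.$$
The first term is non-negative. So is the second, by Brendle's inequality \cite{brendle}, which states that $n\int_\Si f/H\geq(n+1)\int_\Om f$ whenever $H>0$. Hence $\Si$ is totally umbilic, and $\Om$ is a geodesic ball, which we have seen must be centred at $o$.
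\end{proof}

\begin{proof}[Proof of Corollary \ref{GP_cor}]
Take $o=T$, so that $f=-\langle x,T\rangle$. Then $-\langle\underline L,T\rangle=f-\pa_\nu f$ and $\dv_\Si L=H+2$. If $\Om$ is the region bounded by $\Si$, then \eqref{mink_form} gives
$$\int_\Si(H+2)(f-\pa_\nu f)=\int_\Si fH-6\int_\Om f,$$
and we apply Theorem \ref{main_thm}.
\end{proof}

\end{document}
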